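\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\eps{\varepsilon}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\cT{\mathcal{T}}
\def\cY{\mathcal{Y}}
\def\cD{\mathcal{D}}
\def\cN{\mathcal{N}}
\def\cF{\mathcal{F}}
\def\cE{\mathcal{E}}
\def\cU{\mathcal{U}}
\def\cP{\mathcal{P}}
\def\fa{\mathfrak{a}}
\def\fl{\mathfrak{l}}
\def\fn{\mathfrak{n}}
\def\fB{\mathfrak{B}}
\def\bR{\mathbf{R}}

\begin{document}

\centerline{\Large \bf Flutter and tumbling of a body falling in a viscous fluid}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\subsubsection*{Abstract}

A body released in a fluid often flutters or tumbles instead of falling steadily. We prove that both motions occur for the three-dimensional Navier--Stokes equations coupled with Newton's laws, gravity being the only force. We construct a smooth homogeneous body such that, in any light enough fluid, the vertical fall undergoes a supercritical Hopf bifurcation to a time periodic flutter. The same body also has a periodic fall in which it tumbles and drifts sideways. No spectral assumption is made. The lack of a spectral gap is overcome by solving for the mean flow and for the oscillating flow in two different spaces.

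\section{Introduction}

This article deals with the free fall of a rigid body in an incompressible fluid which fills the rest of $\R^3$. The fluid has viscosity $1$ and density $\eps>0$, and gravity is $-ge_2$. The body $B$ is the closure of a smooth bounded domain with connected exterior. Its shape and its density are invariant under $x_1\to-x_1$ and $x_3\to-x_3$, and its center of mass is the origin. Its mass is $m$ and its moment of inertia about $e_3$ is $I$.

We look for falls in which the center of mass moves in the plane $x_3=0$ with velocity $U(t)$, while the body turns about $e_3$ by an angle $\theta(t)$. Let $Q_\theta$ be this rotation, $\Omega=\theta'$ and $Jx=e_3\times x$. In axes of fixed directions attached to the center of mass, the equations are
\begin{equation}\label{NS1}
\eps\bigl(\partial_tu+(u-U)\cdot\nabla u\bigr)-\Delta u+\nabla p=0,\qquad \nabla\cdot u=0\qquad\hbox{in }\R^3\setminus Q_\theta B,
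\end{equation}
\begin{equation}\label{NS2}
u=U+\Omega Jy\quad\hbox{on }Q_\theta\partial B,\qquad u\to0\quad\hbox{as }|y|\to\infty,
\end{equation}
\begin{equation}\label{NS3}
mU'=F-(m-\eps|B|)ge_2,\qquad I\Omega'e_3=\Gamma+\eps g\int_{Q_\theta B}y\times e_2\,dy .
\end{equation}
Here $F$ and $\Gamma$ are the force and the torque exerted on the body by the stress $\nabla u+\nabla u^T-p\,{\rm Id}$. We impose (\ref{NS3}) as equations in $\R^3$. Since $e_3$ is a principal axis of inertia, a solution is then a solution of the problem with six degrees of freedom.

A \emph{periodic fall} is a solution such that $u$, $U$ and $Q_\theta$ have a common period $T$. We require it to be strong, meaning that $\partial_tu$, $\nabla^2u$ and $\nabla p$ are locally square integrable up to the boundary. The condition at infinity means that $u$ is bounded in time with values in $L^4$ and $\nabla u$ with values in $L^2$. The fall \emph{flutters} if $\theta$ is periodic and not constant, and it \emph{tumbles} if $\theta(t+T)\ne\theta(t)$.

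The question goes back to Maxwell \cite{Maxwell}, who asked why a slip of paper rotates and drifts sideways as it falls. Flutter and tumbling have since been documented by many experiments and simulations, see the review \cite{Ern}. They have also been reproduced by ordinary differential equations in which the action of the fluid is given by a model law \cite{Kozlov,Mahadevan,Andersen}. For the Navier--Stokes equations, Weinberger \cite{Weinberger} and Serre \cite{Serre} proved the existence of \emph{steady} falls, which are independent of time in the frame of the body and include screw motions; we refer to \cite{GaldiH} for this theory. To our knowledge, it was open whether any body has a periodic fall which is not steady in this sense. We answer this question for both kinds of motion. More general statements are given in Theorems \ref{thflutter} and \ref{thtumble}.

\begin{theorem}\label{main}
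There exist a homogeneous body $B$, diffeomorphic to a ball, an open interval $\mathcal{I}\ne\emptyset$ and $\eps_0>0$ such that, for every $0<\eps\le\eps_0$:
\begin{itemize}
\item at some value $g=g_\eps$, a pair of eigenvalues of the vertical steady fall crosses the imaginary axis, and this fall is linearly unstable for $g>g_\eps$ close to $g_\eps$;
\item the corresponding Hopf bifurcation is supercritical, and for every $g>g_\eps$ close to $g_\eps$ there is a periodic fall which flutters;
\item for every $g\in\mathcal{I}$ there is a periodic fall which tumbles, and whose mean horizontal velocity is not zero.
\end{itemize}
\end{theorem}

Periodic flows around a body are known to exist when the motion of the body, or the force acting on it, is a given periodic function \cite{GS1,GS2,FT}. Here the system is autonomous and the period is unknown. Hopf bifurcation theorems in exterior domains have been proved for a fixed obstacle \cite{Sazonov,GaldiHopf} and for a body on springs \cite{BGG}, and steady bifurcations of a falling sphere are studied in \cite{GaldiS}. These results assume that an eigenvalue crosses the imaginary axis. In Theorem \ref{main} the crossing is proved, and so is the direction of the bifurcation.

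The obstacle to the classical theory is the essential spectrum, which reaches the origin. We follow the way in which Bian, Grenier and Iooss \cite{BGI} deal with it for boundary layers. They observe that only the zero Fourier mode is responsible for it. They give this mode a space of its own, in which it may have a non zero limit at infinity, invert the linear operator there directly, and close a Lyapunov--Schmidt reduction. We do this with the Fourier modes in time, a splitting which also appears in \cite{Sazonov,GaldiHopf}. Seen from the body, the mean flow tends to an unknown constant, the opposite of the mean velocity of the fall. Unlike in \cite{BGI} it interacts with itself, and we use for it a space introduced in \cite{GaldiX}. Our estimates are uniform in $\eps$ and hold for large motions of the body, including full turns. They reduce the problem to a small perturbation of four ordinary differential equations, which we then analyze.

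Two limitations should be stated. Our falls have a small Reynolds number and are sustained by the inertia of the body, so that we say nothing about oscillations caused by vortex shedding. Also, we do not study their stability.

Section 2 sets up the spaces and the operators. In section 3 we eliminate the fluid. Section 4 is devoted to flutter and section 5 to tumbling. In section 6 we construct the body of Theorem \ref{main}. Three lemmas are proved in the Appendix.

\subsubsection*{Notations}

We set $\T=\R/2\pi\mathbb{Z}$, and we denote by $\hat f_n$ the Fourier coefficients of a function on $\T$ and by $\langle f\rangle=\hat f_0$ its mean. The norms of $L^2(\R^3)$, $L^4(\R^3)$ and $\dot H^{-1}(\R^3)$ are written $\|\cdot\|$, $\|\cdot\|_4$ and $\|\cdot\|_{-1}$. All spaces are complexified, and dot products are bilinear. Constants $C$ and $c_0>0$ never depend on $\eps\le1$.

We fix $R$ with $B\subset\{|x|<R\}$ and set $\fB=\{|x|\le R+1\}$. Let $\cD$ be the space of smooth, compactly supported, divergence free fields on $\R^3$, and $\cD_0$ the subspace of those supported outside $B$. Their completions for the norm $\|\nabla\cdot\|$ are $\cV$ and $\cV_0$. We recall that $\cV_0=\{w\in\cV;\ w=0\hbox{ on }B\}$, that $\cD_0$ is dense in $\cV_0\cap L^2$ for the $H^1$ norm \cite[Ch.~III]{GaldiB}, and that $\|w\|_{H^1(\fB)}\le C\|\nabla w\|$ on $\cV$.

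A vector $z\in\C^3$ is identified with the rigid field $z_1e_1+z_2e_2+z_3Jx$. We fix a real linear map $z\mapsto Ez\in\cD$ such that $Ez=z$ for $|x|\le R$.

\section{Preliminaries}

\subsection{The limit system}

The Stokes resistance of $B$ is the positive definite matrix $\bR$ defined, for real $z$, by
$$
z\cdot\bR z=\min\bigl\{\|\nabla w\|^2;\ w\in\cV\hbox{ real},\ w=z\hbox{ on }B\bigr\}.
$$
By the symmetry $x_1\to-x_1$,
$$
z\cdot\bR z=k_1(z_1-dz_3)^2+k_2z_2^2+cz_3^2,\qquad k_1,k_2,c>0,
$$
where $d$ is the height of the center of resistance above the center of mass. Let
$$
a=\frac{k_1}m,\quad b=\frac{k_2}m,\quad \gamma=\frac cI,\quad \beta=\frac{k_1d}I,\quad \sigma=\gamma+\beta d,\quad A=a+\sigma .
$$
We use the unknowns $V=Q_\theta^TU$, $\zeta=(V_1,V_2,\Omega)$ and $q=(\zeta,\theta)$. For $\eps=0$ the load on the body, in its own frame, is $-\bR\zeta$, and (\ref{NS3}) becomes
\begin{equation}\label{ODE}
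\begin{aligned}
V_1'&=\Omega V_2-a(V_1-d\Omega)-g\sin\theta,&\qquad \Omega'&=-\sigma\Omega+\beta V_1,\\
V_2'&=-\Omega V_1-bV_2-g\cos\theta,&\qquad \theta'&=\Omega .
\end{aligned}
\end{equation}
We write this system $q'=f(q,g)$.

For periodic solutions we use the phase $s=\omega t$. A \emph{motion} is a pair $(q,\omega)$ such that $\zeta$ and $\theta-2Ns$ belong to $H^{3/2}(\T)$, for some integer $N$. Distances between motions with the same $N$ are measured in $H^{3/2}(\T)\times\C$. A motion is \emph{physical} if it is real, $\omega>0$ and $\Omega=\omega\partial_s\theta$. Its velocity is $U=Q_\theta V$.

\subsection{Reduction to a fixed domain}

Changes of variables which follow the body and are the identity far from it are classical \cite{Takahashi}. A cut-off rotation would however wind up when the body tumbles. We avoid this with Dirac's belt trick, namely the fact that two full turns form a contractible loop of $SO(3)$. Let $\mathbf{n}(\rho)$ be a smooth unit vector, equal to $e_3$ for $\rho\le R$ and to $-e_3$ for $\rho\ge R+1$, and let $Q^{\mathbf n}_\theta$ be the rotation of angle $\theta$ about $\mathbf n$. We set
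$$
\Phi_\theta(x)=Q_{\theta/2}\,Q^{\mathbf{n}(|x|)}_{\theta/2}\,x .
$$
This map rotates each sphere $|x|=\rho$, hence is a volume preserving diffeomorphism. It equals $Q_\theta$ on $B$ and the identity outside $\fB$, and $\Phi_0={\rm Id}$. The matrix $P=D\Phi_\theta$ and its inverse are trigonometric polynomials in $\theta/2$.

Consider a physical motion. We extend $u$ to the body by its rigid velocity, and we transform $u$ and the test fields $\varphi$ by
$$
u\circ\Phi_\theta=Pw,\qquad \varphi\circ\Phi_\theta=P\phi .
$$
This preserves the divergence free condition, and $w=\zeta$ on $B$. Using
$$
(\partial_tu)\circ\Phi_\theta=P\partial_tw+\Omega\bigl[(\partial_\theta P)w-D(Pw)P^{-1}\partial_\theta\Phi_\theta\bigr],
$$
we see that the expression
$$
\cN(w;\phi)=\int_{\R^3}\nabla u:\nabla\varphi+\eps(\partial_tu-U\cdot\nabla u)\cdot\varphi-\eps\,u\otimes u:\nabla\varphi
$$
takes the form $\cN(w;\phi)=Lw(\phi)+\eps\,\fn_\theta(w,w,\phi)$, with
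\begin{equation}\label{defL}
Lw(\phi)=\fa_\theta(w,\phi)+\eps\omega\int G_\theta\partial_sw\cdot\phi-\eps\int(U\cdot\nabla w)\cdot\phi+\eps\,\fl(w,\phi).
\end{equation}
Here $\fa_\theta$ is the Dirichlet form in the new variables, $G_\theta=P^TP$, and $\fl=\Omega\fl^0_\theta+U_1\fl^1_\theta+U_2\fl^2_\theta$. We only need the following properties.
\begin{itemize}
\item $\fa_\theta$, $\fl^i_\theta$, $\fn_\theta$ and $G_\theta$ are trigonometric polynomials in $\theta/2$.
\item The coefficients of $\fa_\theta$ and $\fl_\theta^i$ are bounded forms on $\cV\times\cV$. Those of $\fn_\theta$ are bounded on $L^4\times L^4\times\cV$. The matrix $G_\theta-{\rm Id}$ is smooth and supported in $\fB$.
\item $\fa_\theta$ and $G_\theta$ are symmetric, and uniformly coercive for real $\theta$.
\end{itemize}
Equations (\ref{NS1},\ref{NS2}) read $w=\zeta$ on $B$ and $\cN(w;\phi)=0$ for all $\phi\in\cD_0$. We take (\ref{defL}) as the definition of $L$ for all complex motions, physical or not.

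\subsection{Function spaces}

Fix a unit vector $e$ of the plane $x_3=0$, which will be the direction of the mean velocity. For $n\in\mathbb{Z}$ let
$$
|\phi|_n^2=\|\nabla\phi\|^2+\eps|n|\,\|\phi\|^2,
$$
the second term being absent for $n=0$. For $\tau\in\{0,1\}$ we define the spaces $\cT^\tau$ and $\cW^\tau$ of fields $w=\sum\hat w_ne^{ins}$, $\hat w_n\in\cV$, by the norms
$$
\|w\|_{\cT^\tau}^2=\sum_n(1+|n|)^{2\tau}|\hat w_n|_n^2,\qquad
\|w\|_{\cW^\tau}=\|w\|_{\cT^\tau}+\eps\|\partial_e\hat w_0\|_{-1}.
$$
Thus the oscillating modes have finite energy. The mean flow does not, but its derivative along the wake is controlled. Let $\cW_0^\tau$ be the subspace of fields vanishing on $B$. The space $\cY^\tau$ consists of the series $Y=\sum\hat Y_ne^{ins}$ of linear forms on $\cD_0$ such that
$$
\|Y\|_{\cY^\tau}^2=\sum_n(1+|n|)^{2\tau}\sup_{\phi\in\cD_0,\ |\phi|_n\le1}|\hat Y_n(\phi)|^2<\infty .
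$$
Products will be estimated mode by mode, and then summed by
\begin{equation}\label{conv}
\|\mathsf{x}*\mathsf{y}\|_{\ell^2_\tau}\le C\|\mathsf{x}\|_{\ell^2_1}\|\mathsf{y}\|_{\ell^2_\tau},\qquad0\le\tau\le1,
\end{equation}
where $\ell^2_\tau$ is $\ell^2$ with the weight $(1+|n|)^\tau$. This is Young's inequality combined with $\ell^2_1\subset\ell^1$. We will also use, for a bounded matrix $M(x)$ supported in $\fB$ and for $n=j+l$,
\begin{equation}\label{time}
\eps|l|\,\Bigl|\int Mv\cdot\phi\Bigr|\le C\|M\|_{L^\infty}(1+|j|)^{1/2}\,|v|_l\,|\phi|_n .
\end{equation}
Indeed $(\eps|l|)^{1/2}\|v\|\le|v|_l$, and $|l|\le|n|+|j|$ gives $(\eps|l|)^{1/2}\|\phi\|_{L^2(\fB)}\le|\phi|_n+C|j|^{1/2}\|\nabla\phi\|$.

\subsection{Linear operators}

Let $(q_*,\omega_*)$ be a smooth physical motion with mean velocity $\lambda_*e$, $\lambda_*>0$. The principal part of $L$ at this motion is
$$
L_*w(\phi)=\fa_{\theta_*}(w,\phi)+\eps\omega_*\int G_{\theta_*}\partial_sw\cdot\phi-\eps\lambda_*\int\partial_e\hat w_0\cdot\phi .
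$$
By (\ref{conv}) and (\ref{time}), it is bounded from $\cW^\tau$ to $\cY^\tau$, uniformly in $\eps$.

\begin{lemma}\label{lemL}
For $\eps$ small enough and $\tau\in\{0,1\}$, the operator $L_*$ is an isomorphism from $\cW^\tau_0$ onto $\cY^\tau$, and $\|L_*^{-1}\|\le C$.
\end{lemma}

The proof is in Appendix \ref{appL}.

\begin{lemma}\label{lemP}
Let $(q,\omega)$ be a complex motion at distance $\delta\le1$ from $(q_*,\omega_*)$, whose mean velocity is of the form $\lambda e$. Then, for $\tau\in\{0,1\}$,
$$
\|L-L_*\|_{\mathcal{L}(\cW^\tau,\cY^\tau)}\le C(\delta+\eps^{1/2}).
$$
\end{lemma}

\begin{proof}
Since $H^{3/2}(\T)$ is a Banach algebra, $e^{\pm i\theta/2}$ and $U$ are holomorphic functions of the motion with values in $H^{3/2}$. Therefore $\fa_\theta-\fa_{\theta_*}$ contributes $C\delta$ and $\eps\fl$ contributes $C\eps$, by (\ref{conv}). The term $\eps(\omega-\omega_*)\partial_s$ is diagonal and contributes $C\delta$. So does the part of $\eps(\omega G_\theta-\omega_*G_{\theta_*})\partial_s$ which is supported in $\fB$, by (\ref{time}) and (\ref{conv}).

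There remain the terms $\eps\int(\hat U_j\cdot\nabla\hat w_l)\cdot\phi$, in the mode $n=j+l$. If $l\neq0$, an integration by parts bounds such a term by
$$
\eps|\hat U_j|\,\|\hat w_l\|\,\|\nabla\phi\|\le\eps^{1/2}|\hat U_j|\,|\hat w_l|_l\,|\phi|_n .
$$
If $l=0$ and $n\ne0$, it is at most $\eps|\hat U_n|\,\|\nabla\hat w_0\|\,\|\phi\|$, which has the same bound. If $l=n=0$, it differs from the corresponding term of $L_*$ by at most $|\lambda-\lambda_*|\,\eps\|\partial_e\hat w_0\|_{-1}\|\nabla\phi\|$.
\end{proof}

\subsection{Study of the quadratic term}

The following inequality is known, see \cite{GaldiX}. We include a short proof in Appendix \ref{appE}.

\begin{lemma}\label{lemE}
For $v\in\cV$, $\|v\|_4\le C\|\nabla v\|^{3/4}\|\partial_ev\|_{-1}^{1/4}$.
\end{lemma}

It gives $\|\hat w_0\|_4\le C\eps^{-1/4}\|w\|_{\cW^1}$. For $n\ne0$, Ladyzhenskaya's inequality gives $\|\hat w_n\|_4\le C\|\hat w_n\|^{1/4}\|\nabla\hat w_n\|^{3/4}\le C\eps^{-1/8}|\hat w_n|_n$. Hence, by (\ref{conv}), for motions near $(q_*,\omega_*)$,
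\begin{equation}\label{quad}
\|\eps\,\fn_\theta(w,w',\cdot)\|_{\cY^1}\le C\eps^{1/2}\|w\|_{\cW^1}\|w'\|_{\cW^1}.
\end{equation}

\section{Elimination of the fluid}

\begin{proposition}\label{prop}
Let $(q_*,\omega_*)$ be a smooth physical motion with non zero mean velocity. There exist a complex ball $\cU$ centered at $(q_*,\omega_*)$ and, for $\eps$ small enough, holomorphic maps $\cF_\eps:\cU\to H^{1/2}(\T;\C^3)$, real on real motions, with the following properties.
\begin{itemize}
\item[(a)] For every physical motion in $\cU$, the problem (\ref{NS1},\ref{NS2}) has a periodic strong solution for which $F_3=\Gamma_1=\Gamma_2=0$ and
$$
\cF_\eps=\bigl((Q_\theta^TF)_1,\,(Q_\theta^TF)_2,\,\Gamma_3\bigr).
$$
\item[(b)] $\sup_{\cU}\|\cF_\eps+\bR\zeta\|_{H^{1/2}}\to0$ as $\eps\to0$.
\item[(c)] If $q_*=(0,-\lambda_*,0,0)$ is constant, then $\cF_\eps$ commutes with translations in $s$. On constant motions it does not depend on $\omega$, and its first and third components vanish when $V_1=\Omega=\theta=0$.
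\end{itemize}
\end{proposition}

\begin{proof}
\emph{The mean velocity.} Let $\lambda_*e$ be the mean velocity of $q_*$. Near $q_*$ we can write $\langle U\rangle=\lambda Q_\psi e$, where $\lambda$ and $\psi$ are holomorphic and close to $\lambda_*$ and $0$. We replace $\theta$ by $\theta-\psi$. For a physical motion this is a constant rotation of the axes, which affects neither (\ref{NS1},\ref{NS2}) nor the load in the frame of the body. We may thus assume that $\langle U\rangle=\lambda e$.

\emph{The flow.} By Lemmas \ref{lemL} and \ref{lemP}, if $\cU$ and $\eps$ are small, then $L:\cW_0^\tau\to\cY^\tau$ has a uniformly bounded inverse for $\tau=0,1$. Moreover $\|E\zeta\|_{\cW^1}\le C\|\zeta\|_{H^{3/2}}$. For $v\in\cW^1$, let $\mathcal{S}(v)$ be the solution of
\begin{equation}\label{iter}
Lw=-\eps\,\fn_\theta(v,v,\cdot),\qquad w\in E\zeta+\cW^1_0 .
\end{equation}
By (\ref{quad}), $\mathcal{S}$ is a contraction on a ball of $\cW^1$ whose radius is independent of $\eps$. Its fixed point $w$ is the uniform limit of the iterates $\mathcal{S}^j(0)$. It is therefore holomorphic on $\cU$, real on real motions, and $\|w\|_{\cW^1}\le C$.

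For a physical motion, $u$ is a weak solution of (\ref{NS1},\ref{NS2}). It is bounded in time in $L^4\cap\cV$, and $\partial_tu\in L^2_{loc}$. The regularity theory of the steady Stokes system \cite[Ch.~IV]{GaldiB}, applied at each time, shows that it is a strong solution.

\emph{Symmetry.} The map $\Phi_\theta$ does not commute with the reflection $x_3\to-x_3$, so that an argument is needed. For a physical motion, (\ref{iter}) is in the original variables the linear problem
$$
\eps(\partial_t-U\cdot\nabla)u-\Delta u+\nabla p=-\eps\nabla\cdot(u^v\otimes u^v),
$$
with the condition (\ref{NS2}), where $u^v$ corresponds to $v$. If $u^v$ is symmetric, the reflection of $u$ solves the same problem. Let $\tilde w$ be its transform. It coincides with the reflection of $w$ outside $\fB$. It is obtained from $w$ by a diffeomorphism which is smooth in $x$ and $C^1$ in $s$, hence it belongs locally to $L^2(\T;H^1)\cap H^1(\T;L^2)$. Thus $\tilde w-w\in\cW^0_0$, and $\tilde w=w$ because $L$ is injective on this space. By induction all the iterates are symmetric in the original variables. So is their limit, which gives $F_3=\Gamma_1=\Gamma_2=0$.

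\emph{The load.} For $z\in\C^3$ we define
\begin{equation}\label{load}
\cF_\eps\cdot z=-\cN(w;Ez)+\eps\int_B\bigl(\omega\partial_s\zeta+\Omega J\zeta\bigr)\cdot z\,dx,
\end{equation}
where $\zeta$ and $z$ are seen as rigid fields in the integral. For a physical motion, multiply (\ref{NS1}) by the field which corresponds to $Ez$ and integrate by parts. This shows that (\ref{load}) is the work of $(F,\Gamma)$ in the rigid displacement $z$; the integral removes the contribution of $B$ to the inertial terms of $\cN$. This proves (a). Property (c) follows from the uniqueness of the fixed point. For its last assertion, note that $\Phi_0={\rm Id}$ and $e=-e_2$, so that the iteration commutes with $x_1\to-x_1$.

\emph{The limit $\eps\to0$.} We have $\eps\|\partial_sw\|_{H^{1/2}(\T;L^2)}\le C\eps^{1/2}\|w\|_{\cT^1}$. Together with the $L^4$ bounds, this shows that for each fixed $\phi\in\cD$,
\begin{equation}\label{quasi}
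\|\cN(w;\phi)-\fa_\theta(w,\phi)\|_{H^{1/2}(\T)}\le C_\phi\,\eps^{1/2}.
\end{equation}
In particular $\cF_\eps$ is holomorphic with values in $H^{1/2}$.

Let $H_\theta z\in Ez+\cV_0$ be defined by $\fa_\theta(H_\theta z,\cdot)=0$ on $\cV_0$. By coercivity, it is holomorphic in $\theta$ in a strip around the real axis, and it is $4\pi$ periodic. Hence
$$
H_\theta z-Ez=\sum_{\nu\in\mathbb{Z}}e^{i\nu\theta/2}h_\nu,\qquad h_\nu\in\cV_0,\qquad\|\nabla h_\nu\|\le Ce^{-c_0|\nu|}.
$$
For real $\theta$, $H_\theta z$ is the transform of the Stokes flow around $Q_\theta B$. Thus $\fa_\theta(H_\theta z',H_\theta z)=z'\cdot\bR z$, and this identity extends to the strip. As $w-H_\theta\zeta\in\cV_0$, we obtain
\begin{equation}\label{recip}
\fa_\theta(w,H_\theta z)=\zeta\cdot\bR z .
\end{equation}
The field $H_\theta z$ decays too slowly to be used in (\ref{quasi}), so we truncate it. We have
$$
\|e^{i\nu\theta/2}\|_{H^{3/2}}\le C(1+|\nu|)^2\exp\bigl(C|\nu|\,\|\theta-\theta_*\|_{H^{3/2}}\bigr).
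$$
We reduce $\cU$ once and for all so that the exponential is at most $e^{c_0|\nu|/2}$. Then, for any $\delta>0$, there are fields $\phi_\nu\in\cD_0$, all but finitely many of them zero, such that on $\cU$
$$
\sum_\nu\|e^{i\nu\theta/2}\|_{H^{3/2}}\|\nabla(h_\nu-\phi_\nu)\|\le\delta .
$$
Let $\Theta=\sum e^{i\nu\theta/2}\phi_\nu$. Since $\cN(w;\phi_\nu)=0$, (\ref{quasi}) and (\ref{recip}) give, in $H^{1/2}(\T)$,
\begin{align*}
\cN(w;Ez)=\cN(w;Ez+\Theta)&=\fa_\theta(w,Ez+\Theta)+O_\delta(\eps^{1/2})\\
&=\zeta\cdot\bR z+O(\delta)+O_\delta(\eps^{1/2}).
\end{align*}
The integral in (\ref{load}) contributes $O(\eps)$. Letting $\eps$ and then $\delta$ go to $0$ proves (b).
\end{proof}

Newton's laws (\ref{NS3}) now become
\begin{equation}\label{red}
\omega\partial_sq=f(q,g)+\cE_\eps(q,\omega,g),
\end{equation}
where the last component of $\cE_\eps$ is zero and the first three are
$$
{\rm diag}(m,m,I)^{-1}\bigl[\cF_\eps+\bR\zeta+\eps g\,\mathbf{b}(\theta)\bigr],\qquad
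\mathbf{b}(\theta)\cdot z=\int_BQ_\theta^Te_2\cdot z\,dx .
$$
A real solution of (\ref{red}) is a physical motion, hence gives a periodic fall. The map $\cE_\eps$ is holomorphic and tends to $0$ uniformly in $H^{1/2}$. By Cauchy's inequalities, so do its derivatives on a smaller ball. We set $\cE_0=0$.

\section{Study of the bifurcation}

\subsection{Setup}

In this section we assume that
\begin{equation}\label{crit}
d>0,\qquad (k_2-k_1)\,I>m\,(c+k_1d^2),
\end{equation}
that is $\beta>0$ and $b>A$. The system (\ref{ODE}) has the steady solution $q_0(g)=(0,-g/b,0,0)$. Put $V_2=-g/b+Y$. Using $\beta V_1=\theta''+\sigma\theta'$, the system becomes
\begin{align}
\cP(\partial_t,g)\theta&=\beta\theta'Y+\beta g(\theta-\sin\theta),\label{eqth}\\
\beta(Y'+bY)&=-\theta'(\theta''+\sigma\theta')+\beta g(1-\cos\theta),\label{eqY}
\end{align}
where
$$
\cP(\mu,g)=\mu^3+A\mu^2+\Bigl(a\gamma+\frac{\beta g}b\Bigr)\mu+\beta g .
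$$
The characteristic polynomial at $q_0(g)$ is $(\mu+b)\cP(\mu,g)$. Let
$$
\omega_*^2=\frac{ab\gamma}{b-A},\qquad g_*=\frac{A\omega_*^2}\beta .
$$
Then $\cP(\mu,g_*)=(\mu+A)(\mu^2+\omega_*^2)$. Let $\mu_0(g)$ be the root close to $i\omega_*$. Since $\partial_\mu\cP(i\omega_*,g_*)=2i\omega_*(A+i\omega_*)$ and $\partial_g\cP=\beta(\mu+b)/b$,
\begin{equation}\label{trans}
\Re\mu_0'(g_*)=\frac{\beta(b-A)}{2b(A^2+\omega_*^2)}>0 .
\end{equation}

\subsection{Direction of the bifurcation in the limit system}

By (\ref{trans}), the system (\ref{ODE}) has a Hopf branch. We parametrize it by $r=\hat\theta_1>0$, so that $g=g_*+g_2r^2+O(r^4)$.

\begin{lemma}\label{lemS}
Under (\ref{crit}), $g_2>0$.
\end{lemma}

\begin{proof}
We write $\omega$ for $\omega_*$ in the coefficients. By (\ref{eqY}), $Y=O(r^2)$, and then by (\ref{eqth}), $\theta=2r\cos s+O(r^3)$. Since $\beta g_*=A\omega^2$, (\ref{eqY}) gives, at order $r^2$,
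$$
\beta\hat Y_0=\omega^2r^2\,\frac{A-2\sigma}b,\qquad
\beta\hat Y_2=\omega^2r^2\,\frac{A/2+\sigma+i\omega}{b+2i\omega}.
$$
At leading order, the first harmonic of the right hand side of (\ref{eqth}) is $r\bigl[i\omega\beta(\hat Y_0-\hat Y_2)+A\omega^2r^2/2\bigr]=i\omega^3r^3Z$, with
$$
Z=\frac{A-2\sigma}b-\frac{A/2+\sigma+i\omega}{b+2i\omega}-\frac{iA}{2\omega}.
$$
That of the left hand side is $2i\omega(A+i\omega)\,r\,(i\omega(r)-\mu_0(g))$ at leading order, $\omega(r)$ being the frequency. We divide by $2i\omega(A+i\omega)r$, take real parts and use (\ref{trans}). This gives
$$
g_2=-\frac{b\,\omega^2S}{\beta(b-A)},
$$
where
$$
S=\Re\bigl[Z(A-i\omega)\bigr]=\frac{A(A-2\sigma)}b-\frac A2-\frac{bA(A/2+\sigma)+\omega^2(b+A-2\sigma)}{b^2+4\omega^2}.
$$
The last fraction is a convex combination of $A(A/2+\sigma)/b$ and $(b+A-2\sigma)/4$. With $\xi=A/b\in(0,1)$ and $\chi=\sigma/b\in(0,\xi)$, the number $S/b$ is therefore a convex combination of
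$$
\frac{\xi(\xi-1)}2-3\xi\chi\qquad\hbox{and}\qquad(\xi-1)\Bigl(\xi+\frac14\Bigr)-2\chi\Bigl(\xi-\frac14\Bigr).
$$
The first one is negative. The second one is affine in $\chi$, is negative for $\chi=0$, and equals $-\xi^2-\xi/4-1/4$ for $\chi=\xi$. Thus $S<0$.
\end{proof}

\subsection{Bifurcation of a fluttering fall}

\begin{theorem}\label{thflutter}
Assume (\ref{crit}). There exist $\eps_0,r_0>0$ such that the following holds for $0<\eps\le\eps_0$.
\begin{itemize}
\item For $g$ near $g_*$, the system (\ref{NS1},\ref{NS2},\ref{NS3}) has a vertical steady fall with $\theta=0$. The equations linearized at this fall have a solution of finite energy proportional to $e^{\mu_\eps(g)t}$. There is a value $g_\eps$ such that $\mu_\eps(g_\eps)=i\omega_\eps$ with $\omega_\eps>0$, and $\Re\mu_\eps'(g_\eps)>0$.
\item For $0<r\le r_0$ there is a periodic fall with
$$
\theta(t)=2r\cos\omega t+O(r^2),\qquad\omega=\omega_\eps+O(r^2),\qquad g=g_\eps+g_{2,\eps}r^2+O(r^4),
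$$
where $g$ is a continuous and strictly increasing function of $r$.
\end{itemize}
As $\eps\to0$, $(g_\eps,\omega_\eps,g_{2,\eps})\to(g_*,\omega_*,g_2)$. In particular $g_{2,\eps}>0$.
\end{theorem}

\begin{proof}
We apply Proposition \ref{prop} to $(q_0(g_*),\omega_*)$. By (c), on constant motions with $V_1=\Omega=\theta=0$ the system (\ref{red}) is a single equation, $bV_2+g=o(1)$. It has a solution $q_\eps(g)$, holomorphic in $g$, which tends to $q_0(g)$. This is the steady fall.

The operator $\mathcal{M}=\omega_*\partial_s-D_qf(q_0(g_*),g_*)$ maps $H^{3/2}(\T)$ to $H^{1/2}(\T)$. On the mode $n\ne\pm1$ it is invertible, with an inverse of size $O(1/(1+|n|))$. Its kernel is spanned by $e^{is}\mathbf{v}$ and $e^{-is}\bar{\mathbf v}$, where by (\ref{eqth},\ref{eqY}) we may take the $\theta$ component of $\mathbf v$ equal to $1$. We write
$$
q=q_\eps(g)+\alpha e^{is}\mathbf{v}+\alpha'e^{-is}\bar{\mathbf v}+q^\sharp,
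$$
where the $\theta$ component of $q^\sharp$ has no modes $\pm1$. We project (\ref{red}) on the range of $\mathcal{M}$, by a real projection which commutes with translations. The implicit function theorem gives $q^\sharp$ as a holomorphic function of $(\alpha,\alpha',\omega,g)$ on a neighborhood of $(0,0,\omega_*,g_*)$ independent of $\eps$. This function vanishes for $\alpha=\alpha'=0$ and converges uniformly as $\eps\to0$.

Translations act by $(\alpha,\alpha')\to(e^{is_0}\alpha,e^{-is_0}\alpha')$. Hence the modes $n\ne\pm1$ of $q^\sharp$ are at least quadratic in $(\alpha,\alpha')$, and the remaining equation on the mode $1$ has the form
$$
\alpha\,\mathcal{B}_\eps(\alpha\alpha',\omega,g)=0 .
$$
The function $\mathcal{B}_\eps$ is holomorphic and converges uniformly to $\mathcal{B}_0$. For $\alpha=\alpha'=r$ and real $r,\omega,g$, the motion is real and the equation on the mode $-1$ is the conjugate one.

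The function $\mathcal{B}_0(0,\omega,g)$ is a Schur complement of the matrix $i\omega-D_qf(q_0(g),g)$. It is therefore the product of $i\omega-\mu_0(g)$ by a non vanishing holomorphic function. It follows that $\mathcal{B}_\eps(0,\cdot,g)$ has a unique zero $\omega=-i\mu_\eps(g)$ near $\omega_*$, and that $\mu_\eps\to\mu_0$ together with its derivative. At this zero, the derivatives of $q$ and $w$ with respect to $\alpha$ solve the linearized equations, written in the fixed domain. They are proportional to $e^{is}=e^{\mu_\eps t}$, and the mode $\hat w_1$ is in $H^1$. With (\ref{trans}), this proves the first assertion.

Again by (\ref{trans}), the differential of $(\omega,g)\in\R^2\mapsto\mathcal{B}_0(0,\omega,g)\in\C$ is invertible at $(\omega_*,g_*)$. Thus $\mathcal{B}_\eps(r^2,\omega,g)=0$ defines real analytic functions $\omega$ and $g$ of $r^2$, on an interval independent of $\eps$. They converge with their derivatives to those of the limit system. Lemma \ref{lemS} ends the proof.
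\end{proof}

\section{Tumbling}

We call \emph{regular tumbling orbit} a solution of (\ref{ODE}) with the following properties. The function $\zeta$ has a period $T$, $\Omega>0$ and $\theta(t+T)=\theta(t)+4\pi$. The Floquet multiplier $1$ over the period $T$ is algebraically simple. Both components of the mean velocity are different from zero. The existence of such an orbit is an open condition on $(m,I,k_1,k_2,c,d,g)$.

\begin{lemma}\label{lemT}
Fix $m$, $c$, $d>0$ and $k_2>k_1$. If $I$ is large enough and $g=\sqrt\sigma/\beta$, then (\ref{ODE}) has a regular tumbling orbit.
\end{lemma}

\begin{proof}
Let $\eta=\sqrt\sigma$, which tends to $0$ as $I\to\infty$. Let $V=gW$ and $K={\rm diag}(a,b)$. We have $\beta g=\eta$ and $ad/g=\kappa\eta$, where $\kappa=ak_1d^2/(c+k_1d^2)<a$ does not depend on $I$. With $\theta$ as the independent variable, (\ref{ODE}) reads
\begin{gather}
\Omega(W_\theta+JW)+KW+(\sin\theta,\cos\theta)=\kappa\eta\,\Omega e_1,\label{T1}\\
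\Omega\Omega_\theta=\eta W_1-\eta^2\Omega .\label{T2}
\end{gather}
We look for $C^1$ solutions of period $4\pi$. In this proof $\langle\cdot\rangle$ is the mean in $\theta$. Write $\Omega=o+\eta\tilde\Omega$, with $o>0$ constant and $\langle\tilde\Omega\rangle=0$. For $\eta\ne0$, (\ref{T2}) splits into
\begin{equation}\label{T3}
\Omega\tilde\Omega_\theta=W_1-\langle W_1\rangle-\eta^2\tilde\Omega,
\end{equation}
both sides of which have zero mean, and $\langle W_1\rangle=\eta o$. Using the mean of (\ref{T1}), we replace the latter equation by
\begin{equation}\label{T4}
e_1\cdot(oJ+K)^{-1}\Bigl[\kappa oe_1-\bigl\langle\tilde\Omega(W_\theta+JW)\bigr\rangle\Bigr]=o .
\end{equation}
The system (\ref{T1},\ref{T3},\ref{T4}) for $(W,\tilde\Omega,o)$ is smooth at $\eta=0$, where it is triangular. The operator $o(\partial_\theta+J)+K$ is invertible on periodic functions, since $K>0$ and the rest is skew. With $\Lambda=ab+io(a+b)$, we find for $\eta=0$
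$$
W=\Re\Bigl[\frac{e^{i\theta}}\Lambda\bigl(ib-2o,\,-a-2io\bigr)\Bigr],\qquad
\tilde\Omega=\Re\Bigl[\frac{b+2io}{o\Lambda}e^{i\theta}\Bigr].
$$
Hence $W_\theta+JW=(b-a)\Re[(-1,i)e^{i\theta}/\Lambda]$, and
$$
\bigl\langle\tilde\Omega(W_\theta+JW)\bigr\rangle=\frac{b-a}{2o|\Lambda|^2}\,(-b,2o).
$$
The first row of $(oJ+K)^{-1}$ is $(b,o)/(ab+o^2)$. Thus (\ref{T4}) becomes
$$
\frac{(b-a)(b^2-2o^2)}{2o^2\bigl(a^2b^2+o^2(a+b)^2\bigr)}=o^2+(a-\kappa)b .
$$
On $(0,b/\sqrt2\,]$ the left hand side decreases from $+\infty$ to $0$. The right hand side is positive and has a positive derivative. There is therefore a simple root $o$.

The implicit function theorem gives a solution for small $\eta>0$, at which the linearization of (\ref{T1},\ref{T3},\ref{T4}) is invertible. For $\eta\neq0$ this system is deduced from (\ref{T1},\ref{T2}) by invertible linear operations. The linearization of (\ref{T1},\ref{T2}) has thus no non trivial solution of period $4\pi$. This means that $1$ is not an eigenvalue of the return map from $\theta=0$ to $\theta=4\pi$, and hence that the Floquet multiplier $1$ is simple.

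Finally, as $\eta\to0$, the time average of $U/g$ tends to
$$
\langle Q_\theta W\rangle=\frac1{2|\Lambda|^2}\Bigl(o(b-a)^2,\ -(a+b)(ab+4o^2)\Bigr),
$$
and both components of this vector are different from zero.
\end{proof}

\begin{theorem}\label{thtumble}
Assume that (\ref{ODE}) has a regular tumbling orbit for $g=g_1$. Then for all $g$ in a neighborhood of $g_1$ and all small enough $\eps>0$, the system (\ref{NS1},\ref{NS2},\ref{NS3}) has a periodic fall with $\Omega>0$ and $\theta(t+T)=\theta(t)+4\pi$, whose mean horizontal velocity is not zero.
\end{theorem}

\begin{proof}
The orbit defines a smooth physical motion $(q_*,\omega_*)$ with $N=1$ and non zero mean velocity, to which we apply Proposition \ref{prop}. We complete (\ref{red}) with the phase condition $\theta(0)=\theta_*(0)$. At $\eps=0$, the linearization with respect to $(q,\omega)$ is a Fredholm operator of index $0$ from $H^{3/2}\times\R$ to $H^{1/2}\times\R$.

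An element $(\dot q,\dot\omega)$ of its kernel satisfies $(\omega_*\partial_s-D_qf)\dot q=-\dot\omega\,\partial_sq_*$. The multiplier $1$ being algebraically simple, $\dot\omega=0$ and $\dot q$ is a multiple of $\partial_sq_*$. The phase condition then gives $\dot q=0$, since $\Omega_*(0)>0$. The linearization is thus invertible.

As $\cE_\eps\to0$ in $C^1$, the contraction principle gives a real solution of (\ref{red}) for $g$ near $g_1$ and $\eps$ small. It is close to $(q_*,\omega_*)$ in $H^{3/2}$, hence uniformly, and the remaining assertions follow.
\end{proof}

The last formula in the proof of Lemma \ref{lemT} shows that a body which turns counterclockwise drifts to the right. The direction of the drift is fixed by the sense of rotation, as in Maxwell's observation.

\section{A homogeneous body}

We need a body whose mass lies far from its drag. For a compact set $\mathcal K$ and real $z$, let
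$$
\bR_{\mathcal K}(z)=\inf\bigl\{\|\nabla w\|^2;\ w\in\cD\hbox{ real},\ w=z\hbox{ near }\mathcal K\bigr\}.
$$
For a smooth body this is $z\cdot\bR z$. It increases with $\mathcal K$. If $\mathcal K\subset\mathcal K_j$ and $\mathcal K_j\to\mathcal K$ for the Hausdorff distance, then $\bR_{\mathcal K_j}(z)\to\bR_{\mathcal K}(z)$, because each field which is admissible for $\mathcal K$ is admissible for $\mathcal K_j$ when $j$ is large.

Let $\mathcal K_0$ be the horizontal disk $\{x_1^2+x_3^2\le1,\ x_2=0\}$. The classical formulas for oblate spheroids \cite[Ch.~3]{KK} give, in the limit of zero thickness,
$$
\bR_{\mathcal K_0}(z)=\frac{32}3z_1^2+16z_2^2+\frac{32}3z_3^2 .
$$
Let $\mathcal K_\ell$ be the union of $\mathcal K_0$ and of the two segments which join the origin to the points $(\pm\ell,-1,0)$.

\begin{lemma}\label{lemK}
$\bR_{\mathcal K_\ell}=\bR_{\mathcal K_0}$ for every $\ell>0$.
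\end{lemma}

This is proved in Appendix \ref{appK}.

\begin{proof}[Proof of Theorem \ref{main}]
Attach to $\mathcal K_\ell$ two balls of radius $1/j$ centered at $(\pm\ell,-1,0)$. Let $B_j$ be a smooth neighborhood of the resulting set, diffeomorphic to a ball and having our two symmetries. We take it so thin that it lies within distance $2/j$ of $\mathcal K_\ell$ and that its volume outside the two balls is $o(j^{-3})$. We give it the constant density $1/|B_j|$, so that $m=1$.

As $j\to\infty$, the center of mass tends to $(0,-1,0)$. After moving the origin to the center of mass, Lemma \ref{lemK} gives
$$
(I,k_1,k_2,c,d)\to\Bigl(\ell^2,\frac{32}3,16,\frac{32}3,1\Bigr).
$$
These limit values satisfy (\ref{crit}) as soon as $\ell>2$. Only $I$ depends on $\ell$, so that by Lemma \ref{lemT} we can fix $\ell>2$ for which they also admit a regular tumbling orbit. Both conditions are open, hence hold for $B=B_j$ with $j$ large. Theorems \ref{thflutter} and \ref{thtumble} then apply.
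\end{proof}

\begin{remark}
Convex bodies can flutter too. For a prolate spheroid with long axis $[-e_1,e_1]$, we have $k_2/k_1\to2$ and $c/k_1\to2/3$ as the thickness goes to $0$ \cite[Ch.~3]{KK}. If the mass is concentrated near the two tips and slightly below the axis, then $I/m$ is close to $1$ and $d>0$ is small, so that (\ref{crit}) holds.
\end{remark}

\section{Appendix}

\subsection{Proof of Lemma \ref{lemL}}\label{appL}

The operator $L_*$ is real, and we work with real fields. We write $G=G_{\theta_*(s)}$ and $[w]^2=\langle\|\nabla w\|^2\rangle$. Following Kaplan \cite{Kaplan}, we obtain coercivity with the help of the Hilbert transform in time. Let $\mathcal H$ and $D$ be the Fourier multipliers $i\,{\rm sgn}\,n$ and $|n|^{1/2}$. For $w\in\cW_0^0$ let $\tilde w=\mathcal Hw$, so that $\partial_sw=D^2\tilde w$ and $\tilde w$ has zero mean.

The last term of $L_*w$ vanishes when it is tested with $\tilde w$. It also vanishes when it is tested with $w$, since the pairing of $\partial_e\hat w_0\in\dot H^{-1}$ with $\hat w_0$ is zero by Plancherel's formula. Next,
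$$
\Bigl\langle\int G\partial_sw\cdot w\Bigr\rangle=-\frac12\Bigl\langle\int(\partial_sG)w\cdot w\Bigr\rangle\ge-C[w]^2,
$$
because $\partial_sG$ is supported in $\fB$. Finally,
$$
\Bigl\langle\int G\partial_sw\cdot\tilde w\Bigr\rangle
=\Bigl\langle\int D\tilde w\cdot GD\tilde w\Bigr\rangle+\Bigl\langle\int D\tilde w\cdot[D,G]\tilde w\Bigr\rangle
\ge c_0\langle\|Dw\|^2\rangle-C[w]^2 .
$$
Indeed $[D,G]$ vanishes outside $\fB$, and it is bounded on $L^2(\T\times\fB)$ since $\bigl||n|^{1/2}-|l|^{1/2}\bigr|\le|n-l|^{1/2}$. These computations hold for trigonometric polynomials and extend by density. We fix $\delta>0$ small and obtain, for $\eps$ small,
\begin{equation}\label{coer}
\bigl\langle L_*w(w+\delta\mathcal Hw)\bigr\rangle\ge(c_0-C\delta-C\eps)[w]^2+c_0\delta\omega_*\eps\langle\|Dw\|^2\rangle\ge c_1\|w\|_{\cT^0}^2,
\end{equation}
with $c_1>0$ independent of $\eps$. In particular $L_*$ is injective on $\cW_0^0$.

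Let $Y\in\cY^0$. We use the Galerkin method in the spaces of trigonometric polynomials of degree at most $j$, with coefficients in the span of the first $j$ terms of a sequence which is dense in $\cD_0$ for the $H^1$ norm. These spaces are invariant under $\mathcal H$ and $\partial_s$. By (\ref{coer}), the Galerkin solution $w^j$ exists and $\|w^j\|_{\cT^0}\le C\|Y\|_{\cY^0}$. If $Y\in\cY^1$, then $\partial_sw^j$ solves the same Galerkin system with the right hand side
$$
\partial_sY-(\partial_s\fa_{\theta_*})(w^j,\cdot)-\eps\omega_*\int(\partial_sG)\partial_sw^j\cdot(\cdot).
$$
By (\ref{time}) and (\ref{conv}), its norm in $\cY^0$ is at most $\|Y\|_{\cY^1}+C\|w^j\|_{\cT^0}$. Passing to a weak limit, we obtain for $\tau=0,1$ a solution of $L_*w=Y$ which vanishes on $B$ and satisfies $\|w\|_{\cT^\tau}\le C\|Y\|_{\cY^\tau}$.

It remains to estimate the mean flow. The mean of the equation and (\ref{time}) give
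\begin{equation}\label{oseen}
\eps\Bigl|\int\partial_e\hat w_0\cdot\phi\Bigr|\le C\|Y\|_{\cY^0}\|\nabla\phi\|,\qquad\phi\in\cD_0 .
\end{equation}
Let now $\phi\in\cD$. Using a cut-off function and Bogovskii's operator in the shell $R<|x|<R+1$ \cite[Ch.~III]{GaldiB}, we find $\phi'\in\cD$, supported in $\fB$ and equal to $\phi$ for $|x|\le R$, such that $\|\nabla\phi'\|\le C\|\nabla\phi\|$. Then (\ref{oseen}) applies to $\phi-\phi'$, while
$$
\Bigl|\int\partial_e\hat w_0\cdot\phi'\Bigr|\le C\|\nabla\hat w_0\|\,\|\nabla\phi\| .
$$
Thus (\ref{oseen}) holds on $\cD$. Since $\partial_e\hat w_0$ is divergence free, this means that $\eps\|\partial_e\hat w_0\|_{-1}\le C\|Y\|_{\cY^0}$. \qed

\subsection{Proof of Lemma \ref{lemE}}\label{appE}

Write $x=(x_e,x')$, where $x_e=x\cdot e$, and let $(\xi_e,\xi')$ be the dual variables. We use the embedding $\dot H^{1/2}(\R^2)\subset L^4$, then Minkowski's inequality, then the embedding $\dot H^{1/4}(\R)\subset L^4$:
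$$
\|v\|_4\le C\bigl\||D'|^{1/2}v\bigr\|_{L^4_{x_e}L^2_{x'}}\le C\bigl\||D'|^{1/2}v\bigr\|_{L^2_{x'}L^4_{x_e}}\le C\bigl\||D_e|^{1/4}|D'|^{1/2}v\bigr\| .
$$
As $|\xi_e|^{1/4}|\xi'|^{1/2}\le|\xi|^{3/4}(|\xi_e|/|\xi|)^{1/4}$, the result follows from H\"older's inequality in the Fourier variables. \qed

\subsection{Proof of Lemma \ref{lemK}}\label{appK}

Let $w\in\cD$ be equal to $z$ near $\mathcal K_0$, and let $v=w-z$. Consider one of the two segments, and let $\rho$ be the distance to the line which carries it. We apply the homotopy formula of Poincar\'e's lemma to the linear retraction of $\R^3$ onto this line. It gives a smooth field $\Psi$ such that $\nabla\times\Psi=v$ and $\Psi=0$ on the line. Moreover $\Psi=0$ near the origin, since $v$ vanishes there.

Let $\chi_\delta(\rho)$ be a smooth function, equal to $1$ for $\rho\le\delta^2$ and to $0$ for $\rho\ge\delta$, such that
$$
\rho|\chi_\delta'|+\rho^2|\chi_\delta''|\le C/|\log\delta| .
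$$
Let $\chi$ be a fixed cut-off function, equal to $1$ near the segment. The field $w-\nabla\times(\chi\chi_\delta\Psi)$ belongs to $\cD$ and equals $z$ near the segment. For small $\delta$ it coincides with $w$ near the disk and near the other segment, because these sets meet the line only at the origin. Since $|\Psi|\le C\rho$ on the support of $\chi$,
$$
\|\nabla^2(\chi\chi_\delta\Psi)\|^2\le C\delta^2+\frac C{|\log\delta|^2}\int_{\delta^2}^\delta\frac{d\rho}\rho\longrightarrow0 .
$$
Doing the same for the second segment, we obtain $\bR_{\mathcal K_\ell}(z)\le\|\nabla w\|^2$. Hence $\bR_{\mathcal K_\ell}\le\bR_{\mathcal K_0}$, and the reverse inequality holds by monotonicity. \qed

\end{document}
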